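\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[american]{babel}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Gad}{\mathbf{G}_{\mathrm{ad}}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\lara}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
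\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sylow subgroups of group bases]
{Sylow subgroups of group bases of integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ and $H$ be finite groups with isomorphic integral group rings,
and let $p$ be an odd prime. It is shown that $G$ and $H$ have isomorphic
Sylow $p$-subgroups, except possibly when $G/\mathrm{O}_{p'}(G)$ has a
component of one of two explicitly described kinds. Without any
exception, the Sylow $p$-subgroups become isomorphic when the centers of
the layers of $G/\mathrm{O}_{p'}(G)$ and $H/\mathrm{O}_{p'}(H)$ are
factored out.
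\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

This paper is concerned with the question whether the integral group ring
$\ZZ G$ of a finite group $G$ determines the Sylow subgroups of $G$.
A finite group $H$ with $\ZZ H\cong\ZZ G$ can be regarded as a group
basis of $\ZZ G$, that is, as a group of units of augmentation one which
is a basis. The conjectures of Zassenhaus predicted that group bases, and
torsion units of augmentation one, can be conjugated into $G$ by units of
$\mathbb{Q}G$. Both predictions fail \cite{He:01,EM:18}, and $H$ need not
even be isomorphic to $G$. It has long been asked whether a Sylow theorem
for group bases survives. This question is closely related to Scott's
question on defect groups \cite{Sc:87}. The surveys
\cite{Sa:85,KM:17,MR:19} describe the background.

Two kinds of positive answers are known. The F$^{\ast}$-Theorem of
Roggenkamp and Scott implies that Sylow $p$-subgroups of group bases are
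rationally conjugate if $G$ is solvable \cite{KR:93} or, more generally,
$p$-constrained (see \cite{HK:02,KM:17}). For arbitrary $G$, Kimmerle and
Sandling \cite{KS:95} showed that abelian and Hamiltonian Sylow subgroups
are determined. For non-solvable groups, most work on units has been done
one family at a time. A principal tool is Hertweck's observation
\cite{He:06} that the modular representations at one prime restrict the
units whose order involves other primes. We shall also play several
primes against each other, but for an arbitrary finite group.

Let $p$ be odd. Factoring out $\mathrm{O}_{p'}(G)$, we may suppose that
this subgroup is trivial. Then $G$ fails to be $p$-constrained precisely
when its layer $\mathrm{E}(G)$, the product of its components, is
nontrivial. We write $\PSL^{\eta}(n,q)$ for $\PSL(n,q)$ if $\eta=1$, and
for $\PSU(n,q)$ if $\eta=-1$. A component of $G$ with simple quotient $L$
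will be called \emph{exceptional} if its center is nontrivial and one of
the following holds.
\begin{enumerate}
\item[(E1)] $p=3$ and $L=\PSU(4,3)$.
\item[(E2)] $L=\PSL^{\eta}(n,q)$ with $1<(q-\eta)_{p}<n_{p}$, and the
image in $\Out(L)$ of the normalizer of the component contains a diagonal
automorphism of order $p$.
\end{enumerate}

\begin{theorem}\label{MT}
Let $G$ and $H$ be finite groups with $\ZZ G\cong\ZZ H$, and let $p$ be
an odd prime.
\begin{enumerate}
\item[(i)] If $G/\mathrm{O}_{p'}(G)$ has no exceptional component, then
$G$ and $H$ have isomorphic Sylow $p$-subgroups.
\item[(ii)] In any case, the quotients of $G/\mathrm{O}_{p'}(G)$ and
$H/\mathrm{O}_{p'}(H)$ by the centers of their layers have isomorphic
Sylow $p$-subgroups.
\end{enumerate}
\end{theorem}

Nothing is assumed about $\mathrm{O}_{p}(G)$, about the way in which the
components are permuted or their centers are amalgamated, or about the
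composition factors above the layer. Condition (E2) forces $p^{2}$ to
divide $n$. So for $p\geq 5$, for example, a Sylow $p$-subgroup which is
metabelian, or of order at most $p^{p^{2}+p}$, is always determined by
$\ZZ G$. We do not settle the exceptional cases or the prime $2$, and we
obtain isomorphism, not rational conjugacy.

The proof starts from an overorder of the $p$-adic group ring which
contains one idempotent for each component (Section~\ref{Sec:idem}). The
fact that these idempotents commute is enough to recover the permutation
action on the components. This gives a version of the F$^{\ast}$-Theorem
for a large quotient of any finite group (Section~\ref{Sec:rigid}). In
Section~\ref{Sec:desc} we descend to the almost simple groups induced on
the components. Field and graph automorphisms are identified in
Section~\ref{Sec:field}, by means of blocks at primes other than $p$.
Diagonal automorphisms and Schur multipliers are controlled in
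Section~\ref{Sec:diag} by a quadratic relation in the cohomology of the
adjoint algebraic group. The Sylow subgroups are assembled in
Section~\ref{Sec:sylow}. We use the classification of the finite simple
groups. Facts about their automorphisms, Schur multipliers and Sylow
subgroups are taken from \cite[\S\S2.5, 4.10, 6.1, 6.3]{GLS:98}.

\section{Group bases}\label{Sec:bases}

We recall some known results and prove three auxiliary ones. When two
group bases of a ring are compared, objects formed from the second carry
a prime. An object is called \emph{common} if both bases give the same
one. For a subgroup $M$, we write $\widehat{M}$ for the sum of its
elements and $I(M)$ for its augmentation ideal.

Let $H$ be a group basis of $\ZZ G$. For the following facts see
\cite{Sa:85,Seh:93}. The class sums are common, hence so are products and
complex conjugates of characters. There is an isomorphism $M\mapsto M'$
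between the lattices of normal subgroups, with $\widehat{M}=\widehat{M'}$
and $I(M)G=I(M')H$. It preserves chief factors up to isomorphism
\cite{KLST:90}. If $M$ is abelian, then so is $M'$, and both are
isomorphic to the $\ZZ[G/M]$-module $I(M)G/I(M)I(G)$. The extension class
in $\Ext^{2}_{\ZZ[G/M]}(\ZZ,M)$ is then common, being the class of
\[ 0\to M\to I(G)/I(M)I(G)\to\ZZ[G/M]\to\ZZ\to 0. \]

Two deep results will be used. The first is Weiss' theorem \cite{We:88}.
\emph{Let $Q$ be a normal subgroup of a finite $p$-group $P$, and let $M$
be a $\ZZ_{p}P$-lattice. If $M$ is free over $Q$ and $M^{Q}$ is a
permutation lattice, then $M$ is a permutation lattice.} The second is
the F$^{\ast}$-Theorem (see \cite{He:16}). \emph{Let $A'$ be a group
basis of $\ZZ_{p}A$. If $A$ and $A'$ have normal $p$-subgroups $M$ and
$M'$ which contain their centralizers, and $I(M)A=I(M')A'$, then $A$ and
$A'$ are conjugate by a unit of $\ZZ_{p}A$.} It is usually stated for
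automorphisms. To obtain this form, apply it to the flip of
$\ZZ_{p}[A\times A']=\ZZ_{p}A\otimes\ZZ_{p}A$ and project onto one factor
(Kimmerle's trick).

\begin{proposition}\label{perm}
Let $r$ be an odd prime, and let $M$ be a $\ZZ_{r}A$-lattice such that
$M/rM$ is a direct summand of a permutation module. Then
$H^{1}(A,M)=0$. In particular, fixed points of $M/r^{n}M$ lift to fixed
points of $M$.
\end{proposition}
\begin{proof}
We may assume that $A$ is an $r$-group, and show that $M$ is a
permutation lattice. The three indecomposable lattices of a group of
order $r$ reduce to Jordan blocks of sizes $1$, $r-1$ and $r$, so the
claim holds for a central subgroup $A_{0}$ of order $r$. Thus
$M^{A_{0}}$ reduces to $(M/rM)^{A_{0}}$, a permutation module for
$A/A_{0}$. By induction, $M^{A}$ maps onto $(M/rM)^{A}$. The same applies
to all subgroups of $A$, so a permutation basis can be lifted.
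\end{proof}

In the rest of this section, $A'$ is a group basis of $\ZZ_{p}A$, and
$\pi\colon A\to Q$ and $\pi'\colon A'\to Q$ are epimorphisms. Each of them
defines a $Q$-grading of $\ZZ_{p}A$. Equivalently, we have ring
homomorphisms $\gamma,\gamma'\colon\ZZ_{p}A\to\ZZ_{p}A\otimes\ZZ_{p}Q$
with $\gamma(g)=g\otimes\pi(g)$ for $g\in A$, and
$\gamma'(h)=h\otimes\pi'(h)$ for $h\in A'$.

\begin{proposition}\label{lift}
Let $b$ be a central idempotent of $\ZZ_{p}A$ which has degree $1$ for
both gradings. If the two gradings of $\ZZ_{p}Ab$ agree modulo $p$, then
they agree after $A'$ has been conjugated by a unit congruent to $1$
modulo $p$.
\end{proposition}
\begin{proof}
We work in $\ZZ_{p}Ab$, and suppose that the gradings agree modulo
$p^{n}$. Let $h\in A'$ act on $\ZZ_{p}Ab\otimes\ZZ_{p}Q$ by
$y\mapsto\gamma(h)y\gamma'(h)^{-1}$. Modulo $p$ this is conjugation by
$\gamma'(h)$. So by Proposition~\ref{perm} there is a fixed point
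$1+p^{n}\sum_{q}j_{q}\otimes q$. Write $[y]_{q}$ for the component of
degree $q$ of $y$ with respect to $\pi$, and set
$v=\sum_{q}[j_{q}]_{q}$. Comparing the components of bidegree $(q,q)$ in
the fixed point equation gives
\[ [h]_{q}\equiv p^{n}[vh-hv]_{q}\pmod{p^{n+1}}
\quad\text{for all $q\neq\pi'(h)$.} \]
Thus conjugation by $1+p^{n}v$ makes the gradings agree modulo
$p^{n+1}$. Now pass to the limit.
\end{proof}

Let $B$ be the principal block of $\ZZ_{p}A$, viewed as an
$(A\times A')$-module. Let $\OO$ be a complete discrete valuation ring
over $\ZZ_{p}$ with algebraically closed residue field and enough roots
of unity.

\begin{proposition}\label{pquot}
Suppose that $Q$ is an abelian $p$-group and that $\pi$ and $\pi'$ induce
the same ring homomorphism $\ZZ_{p}A\to\ZZ_{p}Q$. Then $\OO B$ is induced
from the subgroup $\Delta=\{(g,h):\pi(g)=\pi'(h)\}$.
\end{proposition}
\begin{proof}
Let $Q\times A$ act on $M=B\otimes\ZZ_{p}Q$ by
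$(q,g)y=q\gamma'(g)y\gamma(g)^{-1}$. Then $M$ is free over $Q$, and
$M^{Q}\cong M/I(Q)M$ is $B$ with the conjugation action. By Weiss'
theorem, $M$ has a basis permuted by $Q\times P$, where $P$ is a Sylow
$p$-subgroup of $A$. The $Q$-orbits form a basis of $B$ permuted by $P$.
The identity of $B$ is fixed and has augmentation one, so there is a
basis vector $y$ of unit augmentation whose $Q$-orbit is $P$-stable. By
hypothesis, the map $M\to\ZZ_{p}Q$ given by augmentation on $B$ is
$A$-invariant. It sends $y$ to a unit, so $P$ fixes $y$.

Let $J$ be the relative trace of $y$ from $P$ to $A$. Then
$\gamma'(x)J=J\gamma(x)$ for all $x\in\ZZ_{p}A$. The image of $J$ in $B$
is central of unit augmentation, so $J$ is a unit of $M$. Now
$\Ind_{\Delta}^{A\times A'}B$ is $M$ with the action
$y\mapsto\gamma(g)y\gamma'(h)^{-1}$. Right multiplication by $J$ turns
this into $y\mapsto\gamma(g)y\gamma(h)^{-1}$, and for that action
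$M=\bigoplus_{q}\gamma(B)q$ is a sum of copies of $B$. Thus $B$ is
projective relative to $\Delta$, and Green's indecomposability theorem
completes the proof.
\end{proof}

\section{The idempotents of the components}\label{Sec:idem}

From now on $H$ is a group basis of $\ZZ G$, the prime $p$ is odd, and
$\mathrm{O}_{p'}(G)=1$. Let $N=\mathrm{E}(G)$, and let
$Z=\mathrm{O}_{p}(N)$ be its center. The group $N$ is the largest perfect
normal subgroup $M$ which centralizes the Frattini quotient of
$\mathrm{O}_{p}(M)$ and for which $M/\mathrm{O}_{p}(M)$ is a product of
minimal normal subgroups of $G/\mathrm{O}_{p}(M)$. Hence $N'$ is the layer
of $H$, and $Z'$ is its center. We set
\[ \bar{G}=G/Z,\qquad X=G/N,\qquad
\bar{N}=N/Z=\prod_{\omega\in\Omega}L_{\omega}, \]
where the $L_{\omega}$ are simple groups, of order divisible by $p$. Let
$Z_{\omega}$ be the center of the component belonging to $\omega$. The
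orbits $\Omega_{i}$ of $G$ on $\Omega$ correspond to minimal normal
subgroups of $\bar{G}$. So they correspond to orbits $\Omega_{i}'$ of the
same length, with isomorphic simple factors.

\begin{proposition}\label{sums}
We have $\sum_{\omega\in\Omega_{i}}\widehat{L_{\omega}}
=\sum_{\omega\in\Omega_{i}'}\widehat{L_{\omega}'}$ in $\ZZ\bar{G}$.
\end{proposition}
\begin{proof}
Let $T$ be the normal subset of $\bar{H}$ which corresponds to
$\bigcup_{\omega\in\Omega_{i}}L_{\omega}\setminus\{1\}$. It is closed
under inversion. An element outside $T\cup\{1\}$ is a product of two
elements of $T$ in at most two ways, since this is so in $\bar{G}$. If
$a,b\in T$ do not commute, then $ab=b\cdot b^{-1}ab=aba^{-1}\cdot a$ are
three factorizations, so $ab\in T$. Given $b\in T$, there is an element
$g$ of some factor $L'$ such that $b^{g}$ does not commute with $b$. Then
$b^{-1}b^{g}$ lies in $S=T\cap L'$, so $S$ generates $L'$. It suffices to
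show that $S\cup\{1\}$ is closed under multiplication, for then the claim
follows by conjugating and counting.

Suppose that $a,b\in S$ and $ab\notin S\cup\{1\}$. Then $a$ and $b$
commute. If some $c\in S$ commuted with none of $a$, $b$ and $ab$, then
$ac$ and $c^{-1}b$ would be noncommuting elements of $S$ with product
$ab$. So there is no such $c$. As $S$ does not centralize $ab$, we have
$a\neq b$. Every element centralizing $ab$ permutes the two
factorizations of $ab$, so it fixes or swaps $a$ and $b$.

Let $S_{a}$ consist of the elements of $S$ which centralize $a$ but not
$b$. Let $c\in S_{a}$, and suppose that $d\in S$ centralizes neither $a$
nor $c$. Then $cd\in S$, and each of $d$ and $cd$ centralizes $b$ or
swaps $a$ and $b$. As $a^{cd}=a^{d}$, the same alternative holds for
both. Thus $b^{cd}=b^{d}$, a contradiction. It follows that $S$
normalizes the proper subgroup $\lara{S_{a}}$ of $L'$, so $S_{a}$ is
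empty. By symmetry all of $S$ centralizes $ab$, which is impossible.
\end{proof}

Let $r$ be any prime and $\Lambda=\ZZ_{r}\bar{G}$. Set
$e_{\omega}=\widehat{L_{\omega}}/|L_{\omega}|$ and
$t_{\omega}=1-e_{\omega}$. By Proposition~\ref{sums}, the central elements
$\sum_{\omega\in\Omega_{i}}t_{\omega}$ are common, and so are the central
idempotents which are polynomials in them. One of these is
$\prod_{\omega\in\Omega_{i}}t_{\omega}$, and its annihilator in $\Lambda$
is $\sum_{\omega\in\Omega_{i}}\widehat{L_{\omega}}\Lambda$. Hence the
bimodules $\sum_{\omega\in\Omega_{i}}e_{\omega}\Lambda$ are common, and so
is the order $\Lambda^{+}$ generated by $\Lambda$ and all $e_{\omega}$.
Factoring out the ideal generated by $I(\bar{N})$ gives a common skew
group ring
\[ \cR\rtimes X,\qquad \cR=\ZZ_{r}[t_{\omega}:\omega\in\Omega]/
(t_{\omega}^{2}-t_{\omega},\,|L_{\omega}|t_{\omega}). \]
We think of the elements of $\cR$ as functions on the subsets $\Sigma$ of
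$\Omega$, with $t_{\omega}$ indicating whether $\omega\in\Sigma$.
Subtracting the value at the empty set from the elements of
$\sum e_{\omega}\ZZ_{r}X$ shows that the $\ZZ_{r}X$-bimodules
\[ W_{i}=\sum_{\omega\in\Omega_{i}}t_{\omega}\,\ZZ_{r}X
\;\subseteq\;\cR\rtimes X \]
are common. All this remains true when $H$ is conjugated by a unit of
$\ZZ_{r}G$.

\section{The action on the components}\label{Sec:rigid}

In this section $r=p$. Let $C$ be the group of those elements of
$\mathrm{C}_{G}(Z)$ which act trivially on $\Omega$. It is the kernel of
the action on common modules, namely $Z$ and the
$W_{i}\otimes_{\ZZ_{p}X}\FF_{p}$. So it corresponds to the analogous
subgroup of $H$. Define
\[ N_{0}/N=\mathrm{O}_{p'}(C/N),\quad \tX=G/N_{0},\quad \tC=C/N_{0},
\quad X_{1}=G/\mathrm{C}_{G}(Z). \]

We note that $\mathrm{O}_{p}(\tC)$ contains its centralizer in $\tC$, so
that $\FF_{p}\tC$ has only one block. Indeed, let $R=\mathrm{O}_{p}(G)$.
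An element of $C$ which centralizes $RN_{0}/N_{0}$ centralizes $R/Z$ and
$Z$, so these elements induce an abelian group on $R$. Also
$\mathrm{C}_{C}(R)/N$ is solvable, because
$\mathrm{C}_{G}(RN)$ is abelian and the groups $\Out(L_{\omega})$ are
solvable. Thus $\tC$ has no components, and $\mathrm{O}_{p'}(\tC)=1$.

\begin{theorem}\label{rigid}
After $H$ has been conjugated by a unit of $\ZZ_{p}G$, the images of $G$
and $H$ in $\ZZ_{p}\tX$ coincide, and $\Omega'$ can be identified with
$\Omega$ so that $t_{\omega}'=t_{\omega}$ in $\cR\rtimes\tX$ for all
$\omega$.
\end{theorem}
\begin{proof}
Units of quotients of $\ZZ_{p}G$ lift, so we may conjugate by them.

\emph{Step 1: the action on $Z$.}
Let $Z\times Z'$ act on $\ZZ_{p}G$ by left and right multiplication. Both
factors act freely, and $Z'$ acts trivially on the $Z$-fixed points. By
Weiss' theorem there is a permutation basis, and its stabilizers are
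graphs of isomorphisms $\rho\colon Z'\to Z$. Therefore
$\FF_{p}\bar{G}=\bigoplus_{\rho}M_{\rho}$, where $M_{\rho}$ is the image
of the fixed points of the graph of $\rho$. We have
$gM_{\rho}h=M_{g\rho h}$ for $g\in G$ and $h\in H$. So each orbit of
$G\times H$ on the maps $\rho$ gives a sum of blocks. Let $M$ be the one
containing the principal block. The one-dimensional space
$M\otimes_{H}\FF_{p}$ is a direct sum indexed by the $H$-orbits in this
orbit, and $G$ permutes the summands transitively. Hence $H$ is
transitive on the orbit, and likewise $G$. A choice of $\rho$ now
identifies $H/\mathrm{C}_{H}(Z')$ with $X_{1}$, and
$M=\bigoplus_{q\in X_{1}}M_{q}$ is a graded bimodule.

Let $b$ be the sum of the block idempotents of $\Lambda$ which do not
annihilate $\ZZ_{p}X_{1}$. It is the principal block idempotent of
$\mathrm{C}_{G}(Z)/Z$. It is also that of $C/Z$, since an element
centralizing a Sylow $p$-subgroup of $\bar{N}$ acts trivially on
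$\Omega$. The same holds for $H$. In particular, $b$ is central in
$\Lambda^{+}$ and maps to $1$ in $\ZZ_{p}\tX$. The grading gives
$M\otimes_{H}\FF_{p}X_{1}\cong\FF_{p}X_{1}$, so $bM=\FF_{p}\bar{G}b$. As a
left module over $\FF_{p}[\mathrm{C}_{G}(Z)/Z]b$, this is free of rank
$|X_{1}|$, and it is a sum of $|X_{1}|$ copies of $bM_{1}$. So $bM_{1}$ is
free on one generator, necessarily a unit of $\FF_{p}\bar{G}b$. We
conjugate by this unit and apply Proposition~\ref{lift}. Then
\begin{equation}\label{graded}
\text{$G$ and $H$ define the same $X_{1}$-grading on $\Lambda b$.}
\end{equation}
The elements $t_{\omega}b$ and $t_{\omega}'b$ have degree $1$. All units
used in the remaining steps will have images of degree $1$ in
$\FF_{p}\tX$.

\emph{Step 2: the action on $\Omega$, modulo $p$.}
The idea, as in the duality theory of Doplicher and Roberts
\cite{DR:89}, is to recover a group from a flip. Consider the ring
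$(\cR/p\cR)\rtimes\tX$ and its common subbimodule
$W=\bigoplus_{\omega}t_{\omega}\FF_{p}\tX$. Restriction to the
one-element subsets identifies $W$ with the common ring
$\cE=\FF_{p}^{\Omega}\rtimes\tX$. Evaluation at the subset $\Omega$ gives
a common bimodule map $\tr\colon\cE\to\FF_{p}\tX$, which sums the values
of a function. Tensor products being taken over $\FF_{p}\tX$, we have
$\cE^{\otimes n}=\FF_{p}^{\Omega^{n}}\rtimes\tX$.

The kernel of the multiplication map from $W\otimes W$ to
$(\cR/p\cR)\rtimes\tX$ is spanned over $\FF_{p}\tX$ by the antisymmetric
functions on $\Omega^{2}$. The symmetric functions span its orthogonal
complement for the pairing
$(w_{1}\otimes w_{2},w_{3}\otimes w_{4})\mapsto
\tr(w_{1}\tr(w_{2}w_{3})w_{4})$ on $\cE\otimes\cE$. Hence the flip of
$\cE\otimes\cE$ is common. So are, in consequence, the action of the
symmetric group $S_{n}$ on $\cE^{\otimes n}$ and the ring structure of
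$\cE^{\otimes n}$. The indicator function of the pairs of distinct points
is common too, being the identity of the ideal generated by the
antisymmetric functions.

Take $n=|\Omega|$, and let $T$ be the set of orderings of $\Omega$. We
obtain a common $X_{1}$-graded ring $\cB=\FF_{p}^{T}\rtimes\tX$ with a
common action of $S_{n}$, whose fixed ring is $\FF_{p}\tX$. Its part
$\cB_{1}$ of degree $1$ is a product of full matrix rings, all of the same
size $m$, over the indecomposable ring $\FF_{p}\tC$. The indicator
functions $\delta_{t}$ ($t\in T$) are the diagonal matrix units. The same
description holds for $H$, with the same $m$, since there are $n!/m$
blocks. By the Krull--Schmidt theorem, a given $\delta'_{t'}$ is
equivalent in $\cB_{1}$ to some $\delta_{t}$, say by means of
$a\in\delta_{t}\cB_{1}\delta'_{t'}$. Then $\sum_{s\in S_{n}}s(a)$ is a
unit of degree $1$ in $\FF_{p}\tX$ which conjugates $s(\delta'_{t'})$ to
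$s(\delta_{t})$ for all $s$. We conjugate by it, and identify $\Omega'$
with $\Omega$ through $t'$ and $t$. Now $t_{\omega}'=t_{\omega}$ in $W$.
So the image of $h\in H$ in $\FF_{p}\tX$ is supported on elements which
permute $\Omega$ as $h$ does. Together with \eqref{graded}, this shows
that $G$ and $H$ define the same $G/C$-grading on $\FF_{p}\tX$.

\emph{Step 3: conjugacy.}
By Proposition~\ref{lift} we may assume that these gradings agree on
$\ZZ_{p}\tX$. Let $V$ be the regular $\FF_{p}[G/C]$-module. Then
$V\rtimes\tX'$ is a group basis of $\ZZ_{p}[V\rtimes\tX]$. The normal
subgroups $V\rtimes\mathrm{O}_{p}(\tX)$ and $V\rtimes\mathrm{O}_{p}(\tX')$
contain their centralizers and define the same ideal. By the
F$^{\ast}$-Theorem, some unit conjugates one group basis to the other.
It normalizes $V$, which is the kernel of the map to $\ZZ_{p}\tX$ in both
bases. By Coleman's lemma (see \cite{He:16}) we may assume that it
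centralizes $V$. Its image in $\FF_{p}\tX$ then lies in $\FF_{p}\tC$.
After conjugation we have $\tX'=\tX$, and still
$t_{\omega}'\equiv t_{\omega}$ modulo $pW_{i}$ for $\omega\in\Omega_{i}$.
Here and in the next step, $W_{i}$ is taken in $\cR\rtimes\tX$.

\emph{Step 4: higher powers of $p$.}
Suppose that $t_{\omega}'=t_{\omega}+p^{n}d_{\omega}$ with
$d_{\omega}\in W_{i}$ and $n\geq 1$. Only those $\omega$ matter for which
$p^{n+1}$ divides $|L_{\omega}|$, and we discard the others. Modulo $p$,
write $d_{\omega}=\sum_{x\in\tX}l_{\omega,x}\,x$ with linear forms
$l_{\omega,x}$ in the $t_{\nu}$. Since $t_{\omega}'$ is idempotent,
$(t_{\omega}+t_{x\omega}-1)l_{\omega,x}=0$. Evaluation at subsets with one
or two elements gives $l_{\omega,x}=a_{\omega,x}(t_{\omega}-t_{x\omega})$
with $a_{\omega,x}\in\FF_{p}$. Since $t_{\omega}'$ and $t_{\nu}'$ commute,
\[ (a_{\omega,x}-a_{\nu,x})(t_{\omega}-t_{x\omega})(t_{\nu}-t_{x\nu})=0. \]
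If $x$ moves both $\omega$ and $\nu$, some subset separates $\omega$ from
$x\omega$ and $\nu$ from $x\nu$. So $a_{\omega,x}$ has one value $a_{x}$
for all $\omega$ moved by $x$. Set $a_{x}=0$ if there is no such
$\omega$. As $\tX$ permutes the $t_{\omega}'$, the function
$x\mapsto a_{x}$ is a class function. Lift $\sum a_{x}x$ to a central
element $a$ of $\ZZ_{p}\tX$. Then $d_{\omega}\equiv t_{\omega}a-at_{\omega}$
modulo $p$. So conjugation by $1+p^{n}a$ fixes $\tX$ and replaces $n$ by
$n+1$. After finitely many steps we are done.
\end{proof}

Whenever we work at the prime $p$, we assume from now on that $H$ has been
conjugated in this way.

\section{Descent to almost simple groups}\label{Sec:desc}

Fix $\omega\in\Omega_{i}$. A subscript $\omega$ on $\bar{G}$, $X$ or $\tX$
denotes the stabilizer. Set
\[ L=L_{\omega},\qquad
\Gamma=\bar{G}_{\omega}\Big/\prod_{\nu\neq\omega}L_{\nu},\qquad
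A=\Gamma/\mathrm{C}_{\Gamma}(L),\qquad Y=A/L. \]
Thus $\Gamma/L=X_{\omega}$ and $Y\leq\Out(L)$. Let $\Irr(\Gamma|L)$ be
the set of irreducible characters of $\Gamma$ which are nontrivial on
$L$. Induction from $\bar{G}_{\omega}$ maps it bijectively onto the set of
irreducible characters of $\bar{G}$ on which both
$\sum_{\nu\in\Omega}t_{\nu}$ and $\sum_{\nu\in\Omega_{i}}t_{\nu}$ act as
$1$. This set is common, so we may identify $\Irr(\Gamma|L)$ with
$\Irr(\Gamma'|L')$.

\begin{proposition}\label{desc}
Let $r$ be an odd prime dividing $|L|$. Then $\ZZ_{r}\Gamma'$ can be
identified with $\ZZ_{r}\Gamma$, compatibly with the identification of
characters, and so that $I(L)\Gamma$ is common. For $r=p$ we can arrange
the following.
\begin{enumerate}
\item[(i)] $\Gamma$ and $\Gamma'$ have the same image in
$\ZZ_{p}\tX_{\omega}$, the maps being the natural ones.
\item[(ii)] For a bounded complex $V$ of $\ZZ_{p}\tX_{\omega}$-modules,
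the map
\[ \Ext^{\ast}_{\ZZ_{p}\Gamma}(\ZZ_{p},V)\to
\Ext^{\ast}_{\Lambda}(\ZZ_{p},\Ind_{\tX_{\omega}}^{\tX}V) \]
given by inflation and Shapiro's lemma is common.
\item[(iii)] Some sum of blocks of $\ZZ_{p}\Gamma$ which includes the
principal block is, as a $(\Gamma\times\Gamma')$-module, induced from the
group of pairs having equal images in $X_{1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\delta_{\nu}$ be the indicator function of $\nu\in\Omega_{i}$. Let
$\cM$ be the quotient of $\ZZ_{r}^{\Omega_{i}}\rtimes\bar{G}$ by the ideal
generated by the $\delta_{\nu}I(L_{\nu_{1}})$ with
$\nu_{1}\in\Omega\setminus\{\nu\}$. It is a full matrix ring over
$\delta_{\omega}\cM\delta_{\omega}=\ZZ_{r}\Gamma$, and tensoring with
$\cM\delta_{\omega}$ is induction to $\bar{G}$. Set
$E=\ZZ_{r}^{\Omega_{i}}\rtimes X$. Then $\cM$ is the pullback, over
$E/|L|E$, of $E$ and of the factor of $\Lambda^{+}$ which belongs to the
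one-element subsets of $\Omega_{i}$. This factor and its map onto
$E/|L|E$ are common. To identify $\cM'$ with $\cM$ as rings under
$\Lambda$, it therefore suffices to lift the $\delta_{\nu}'$ from $E/|L|E$
to orthogonal idempotents of $E$ which are permuted by $X'$.

The conjugation action of $X'$ on $E/rE$ permutes a basis. By
Proposition~\ref{perm}, $\delta_{\omega}'$ has a lift fixed by
$X_{\omega}'$, and we can take it to be idempotent. Let $y_{\nu}$ be its
$X'$-conjugates and $y$ their sum. Then $E=\bigoplus Ey_{\nu}$, and the
components $y^{-1}y_{\nu}$ of $1$ are as required. By the Krull--Schmidt
theorem, $\delta_{\omega}'$ is conjugate to $\delta_{\omega}$ in $\cM$.
This gives the first assertion. Any two systems of lifts,
$\delta_{\nu}'$ and $\delta_{\nu}''$, are conjugate by
$\sum\delta_{\nu}''\delta_{\nu}'\in 1+|L|E$. This element defines a unit
of $\cM$ which centralizes $\Lambda$.

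Let $r=p$. On the direct factor
$\widetilde{E}=\ZZ_{p}^{\Omega_{i}}\rtimes\tX$ of $E$ we can take
$\delta_{\nu}'=\delta_{\nu}$, by Theorem~\ref{rigid}. Units of
$\widetilde{E}$ which commute with $\delta_{\omega}$ lift to such units of
$\cM$. So the unit conjugating $\delta_{\omega}'$ to $\delta_{\omega}$ can
be chosen with image $1$ in $\widetilde{E}$. This gives (i). It also gives
(ii), since the map in question is induction followed by composition with
the diagonal map $\ZZ_{p}\to\ZZ_{p}^{\Omega_{i}}$.

For (iii), return to the position of $H$ in \eqref{graded}. There the
lifting can be carried out so that the $\delta_{\nu}'b$ have degree $1$
in $\cM b$. Let $u$ be the unit by which $H$ was conjugated afterwards.
By the conjugacy of any two systems of lifts,
\[ \bigoplus_{q\in X_{1}}\delta_{\omega}(\cM b)_{q}\,
\delta_{\omega}'u^{-1} \]
is a direct summand of the $(\Gamma\times\Gamma')$-module
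$\ZZ_{p}\Gamma$. A pair $(g,h)$ sends the $q$-th term to the
$gqh^{-1}$-th. Since $u$ has degree $1$ in $\FF_{p}\tX$, the image of this
sum in $\widetilde{E}/p\widetilde{E}$ is $\FF_{p}\tX_{\omega}$ with its
usual grading. So the terms indexed by the orbit of $q=1$ form a summand
which contains the principal block.
\end{proof}

Characters can now be multiplied in two ways. We write $\chi_{1}\chi_{2}$
for the product formed in $\Gamma$, and $\chi_{1}\ast\chi_{2}$ for the one
formed in $\Gamma'$. Set $\cX=\Irr(A|L)$.

\begin{proposition}\label{chars}
We have $\cX=\cX'$, and the quotient $\ZZ_{r}A$ of $\ZZ_{r}\Gamma$ is
common for every $r$ as in Proposition~\ref{desc}. Suppose that
$\chi_{0}\in\cX$ is irreducible on $L$, and let $\lambda'$ be a linear
character of $Y'$ of $p$-power order.
\begin{enumerate}
\item[(i)] There is a unique linear character $\lambda$ of $Y$ with
$\chi_{0}\ast\lambda'=\chi_{0}\lambda$. It satisfies
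$\chi\ast\lambda'=\chi\lambda$ for all $\chi\in\cX$ not lying over
$\chi_{0}|_{L}$.
\item[(ii)] If $\chi\ast\lambda'=\chi\lambda$ for all $\chi\in\cX$, then
$\lambda$ and $\lambda'$ are the same character of $\tX_{\omega}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\chi_{1},\chi_{2},\chi_{3}\in\Irr(\Gamma|L)$. Write
$\chi_{1}\chi_{2}=(\chi_{1}\chi_{2})^{L}+\chi_{1}\circ\chi_{2}$, where the
first term collects the constituents which are trivial on $L$. Call
$\chi_{1}$ and $\chi_{2}$ \emph{related} if they lie over the same orbit
in $\Irr(L)$. This happens if and only if
$\Ind\chi_{1}\cdot\Ind\bar{\chi}_{2}$ has a constituent trivial on
$\bar{N}$, so the notion is common. In a product of three induced modules,
$\bar{N}$ has fixed points only where the three points of $\Omega_{i}$
coincide. So the trivial character has the same multiplicity in
$\chi_{1}\chi_{2}\chi_{3}$ as in the product of the induced characters.
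Hence $\circ$ is common. If $\chi_{3}$ is not related to $\bar{\chi}_{2}$,
associativity gives
\begin{equation}\label{assoc}
(\chi_{1}\chi_{2})^{L}\chi_{3}
=\chi_{1}\circ(\chi_{2}\circ\chi_{3})-(\chi_{1}\circ\chi_{2})\circ\chi_{3},
\end{equation}
so this character is common as well.

Regard $\cX'$ as a set of characters of $\Gamma$. It is closed under
complex conjugation and under taking constituents of $\circ$-products.
Let $\theta$ be a constituent of $(\chi_{1}\chi_{2})^{L}$, with
$\chi_{1},\chi_{2}\in\cX'$. We claim that the constituents of
$\theta\chi$ lie in $\cX'$ for all $\chi\in\cX'$. This follows from
\eqref{assoc} unless $\chi$ is related to $\bar{\chi}_{2}$. In that case
choose $\chi_{3}\in\cX'$ not related to $\chi$, and a constituent
$\chi_{4}$ of $\bar{\chi}_{3}\chi=\bar{\chi}_{3}\circ\chi$. Then
$\theta\chi$ is contained in $(\theta\chi_{3})\circ\chi_{4}$, and the
claim follows again. Thus $\cX'$ contains every constituent, nontrivial
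on $L$, of any product of its members. By Burnside's theorem
$\cX'=\Irr(\Gamma/M|L)$ for a normal subgroup $M$ with $M\cap L=1$. So
$\cX'\supseteq\cX$, and equality holds by symmetry. It follows that
$\mathrm{C}_{\Gamma'}(L')$ maps into $1+\widehat{L}\,\ZZ_{r}A$. This group
embeds in $1+r\ZZ_{r}Y$, which is torsion-free. By symmetry, $\ZZ_{r}A$ is
common.

The character $\chi_{0}\ast\lambda'$ is related to $\chi_{0}$ and has the
same degree. So Gallagher's theorem provides $\lambda$. The rest of (i)
follows from \eqref{assoc}, with $\chi_{2}=\bar{\chi}_{0}$ and with
$\chi_{1}=\chi_{0}$ and $\chi_{1}=\chi_{0}\lambda$ in turn.

In (ii), $\lambda$ has $p$-power order. Let $\lambda_{1}$ be the character
of $A$ which agrees with $\lambda'$ on $\ZZ_{p}A$. By
Proposition~\ref{pquot}, $\chi\ast\lambda'=\chi\lambda_{1}$ for all $\chi$
in the principal $p$-block of $A$. If this block contains some
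$\chi\in\cX$ of degree prime to $p$, then taking determinants gives
$\lambda=\lambda_{1}$, as desired. To find $\chi$, let $P$ be a Sylow
$p$-subgroup of $A$. By Tate's theorem \cite[IV.4.7]{Hup:67}, $P$ has a
linear character $\theta$ which is nontrivial on $P\cap L$. All
constituents of $\Ind_{P}^{A}\theta$ lie in $\cX$. Its part in the
principal block has the same degree as that of $\Ind_{P}^{A}1$. By the
Brauer construction, this degree is congruent modulo $p$ to
$|\mathrm{N}_{A}(P):P\mathrm{C}_{A}(P)|$, so it is prime to $p$.
\end{proof}

\section{Field and graph automorphisms}\label{Sec:field}

We keep the notation of Section~\ref{Sec:desc} and fix an isomorphism
$L'\cong L$. A $p$-subgroup of $\tX_{\omega}$ lifts to $X_{\omega}$ and to
$X_{\omega}'$, uniquely up to conjugacy. So it has two homomorphisms to
$\Out(L)$, and these have to be compared. Unless $L$ is of Lie type,
$\Out(L)$ is a $2$-group and there is nothing to do.

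Let $L$ be of Lie type, with parameter $q=\ell^{f}$. Our convention is
that ${}^{2}\!A_{n}(q)\leq A_{n}(q^{2})$ and
${}^{2}\!B_{2}(q)\leq B_{2}(q)$. Let $\Phi_{p}$ be the Sylow $p$-subgroup
of the group of field automorphisms. It is the largest abelian
$p$-quotient of $\Out(L)$, because diagonal and graph automorphisms of odd
order are inverted in $\Out(L)$. We obtain homomorphisms
$\varphi,\varphi'\colon\tX_{\omega}\to\Phi_{p}$. They will be compared
through blocks of cyclic defect, which were used for automorphisms of
group rings of simple groups in \cite{BHK:95}.

\begin{proposition}\label{field}
We have $\varphi=\varphi'$.
\end{proposition}
\begin{proof}
We may assume that $\Phi_{p}\neq 1$. Define $e$ by the following table.
\[ \begin{array}{c|cccc}
L & A_{n-1} & {}^{2}\!A_{n-1}\ (n\text{ odd}),\,B_{n},\,C_{n},\,{}^{2}\!D_{n}
& {}^{2}\!A_{n-1}\ (n\text{ even}),\,D_{n} & {}^{2}\!B_{2}\\ \hline
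e & n & 2n & 2n-2 & 4
\end{array} \]
\[ \begin{array}{c|cccc}
L & G_{2},\,{}^{2}G_{2} & {}^{3}\!D_{4},\,F_{4},\,{}^{2}\!F_{4},\,E_{6}
& {}^{2}\!E_{6},\,E_{7} & E_{8}\\ \hline
e & 6 & 12 & 18 & 30
\end{array} \]
By Zsigmondy's theorem there is a prime $r$ modulo which $\ell$ has order
$ef$, unless $L=\PSL(2,8)$. This prime is odd and does not divide
$|\Out(L)|$. A Sylow $r$-subgroup $R$ of $L$ is cyclic and nontrivial.
Let $\vartheta\colon\mathrm{N}_{\Aut(L)}(R)\to\FF_{r}^{\times}$ describe
the action on $R$. The order of $\vartheta(\mathrm{N}_{L}(R))$ divides
$e$, and it is $4$ for ${}^{3}\!D_{4}$. The Frobenius map of the prime
field sends a generator of $R$ to an inner-diagonal conjugate of its
$\ell$-th power. So $\ell$ lies in the image of $\vartheta$, and
$|\Phi_{p}|$ divides the index of $\vartheta(\mathrm{N}_{L}(R))$ in this
image. For $\PSL(2,8)$ the same conclusion holds with $r=7$. Thus some
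power $\vartheta^{j}$ defines a character of $\Out(L)$ which comes from a
faithful character of $\Phi_{p}$.

By the Green correspondence, the $2j$-th syzygy of the trivial
$\ZZ_{r}\Aut(L)$-lattice has rank one and affords the lift of this
character or of its inverse. Let $\lambda$ and $\lambda'$ be its
restrictions to $A$ and $A'$. If $\chi\in\cX$ has positive $r$-defect, the
$2j$-th syzygy of a lattice affording $\chi$ affords $\chi\lambda$. Since
$\ZZ_{r}A=\ZZ_{r}A'$, it also affords $\chi\ast\lambda'$. This applies to
all $\chi$ lying over the Steinberg character, which extends to $A$ (see
\cite{Ma:08}). Now Proposition~\ref{chars}(i) and (ii) show that
$\lambda=\lambda'$ on $\tX_{\omega}$.
\end{proof}

\begin{proposition}\label{graph}
Suppose that $L$ has no outer diagonal automorphism of order $p$. Then
the two homomorphisms from a $p$-subgroup of $\tX_{\omega}$ to $\Out(L)$
are conjugate.
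\end{proposition}
\begin{proof}
Unless $p=3$ and $L=D_{4}(q)$, the kernel of $\Out(L)\to\Phi_{p}$ is a
$p'$-group, and Proposition~\ref{field} applies. In the remaining case,
$\Out(L)$ is an extension of a $3'$-group by $\Phi_{3}\times S_{3}$. The
group $Y_{0}=Y/\mathrm{O}_{3'}(Y)$ is the image of $Y$ in its principal
block, so it is a common quotient of $\tX_{\omega}$. A $3$-element $x$ of
$Y_{0}$ has two images in $\Phi_{3}\times S_{3}$, with the same first
coordinate. Call $x$ \emph{pure} if the second coordinate is trivial. It
suffices to show that being pure is a common property, since then the
second coordinates agree up to inversion on a Sylow $3$-subgroup.

If $Y_{0}$ is nonabelian, it is the direct product of $S_{3}$ and a
subgroup of $\Phi_{3}$, and the pure elements form its center. Otherwise
$Y_{0}$ is an abelian $3$-group. If $\varphi(x)=1$, then $x$ is pure only
if $x=1$. So let $\varphi(x)\neq 1$, with fixed field of order
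$q_{0}=\ell^{f_{0}}$. Let $r$ be a prime modulo which $\ell$ has order
$12f_{0}$. It divides $|{}^{3}\!D_{4}(q_{0})|$ and $|L|$, but neither
$|D_{4}(q_{0})|$ nor $|\Out(L)|$. If $x$ is not pure, its preimage in $A$
contains an element centralizing ${}^{3}\!D_{4}(q_{0})$, hence an
$r$-singular element. If $x$ is pure, each element of the preimage has a
power in the coset of $L$ which contains the $q_{0}$-Frobenius. By Lang's
theorem, the centralizer in $L$ of this power embeds in the adjoint group
$D_{4}(q_{0})$. So the preimage contains no $r$-singular element.

Let $U_{x}$ be the space of those complex combinations of $\cX$ which are
supported on the preimage of $x$. Every coset of $L$ meets at least two
classes of $A$, since an extension of the Steinberg character is nonzero
with mean zero on it. Hence $x$ is pure if and only if $U_{x}$ lies in
the span of the characters which are projective at $r$. This span is
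common, because $\ZZ_{r}A$ is. Finally, $L$ has at least three nontrivial
unipotent characters which extend to $\Aut(L)$
\cite[Theorems~2.4, 2.5]{Ma:08}. Applying Proposition~\ref{chars} to them
gives $\chi\ast\lambda=\chi\lambda$ for all $\chi\in\cX$ and all linear
characters $\lambda$ of $Y_{0}$. So $U_{x}$, a simultaneous eigenspace of
these operators, is common too.
\end{proof}

\section{The groups $\PSL^{\eta}(n,q)$ and $E_{6}^{\eta}(q)$}\label{Sec:diag}

Now suppose that $L$ has an outer diagonal automorphism of order $p$. Then
$L=\PSL^{\eta}(n,q)$, or $L=E_{6}^{\eta}(q)$ and we set $n=3$. In both
cases $p$ divides $n$ and $q-\eta$. The $p$-part of the universal central
extension of $L$ need not extend to $\Aut(L)$. It does extend if the
multiplier is replaced by a complex, which we now describe.

Let $\bG$ be the simply connected group over $\overline{\FF}_{\ell}$, and
$\Gad$ the adjoint group, both regarded as abstract groups. Let
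$\cA\cong\ZZ\times C_{2}$ be generated by the Frobenius map $F_{\ell}$ and
a graph automorphism $\sigma$, the inverse transpose in type $A$. Set
$F=F_{\ell}^{f}$ if $\eta=1$, and $F=F_{\ell}^{f}\sigma$ if $\eta=-1$. Then
\[ \Aut(L)=(\Gad^{F}\rtimes\cA)/\lara{F}. \]
For a group $S$ with a homomorphism to $\cA/\lara{F}$, let $S^{+}$ be the
extension of $S$ by $\lara{F}$ pulled back from $\cA$. Let $F_{\ell}$ and
$\sigma$ act on $\ZZ_{p}(j)=\ZZ_{p}$ as $\ell^{j}$ and $(-1)^{j}$. The
$p$-part of the center of $\bG$ is $\mu=\ZZ_{p}(1)/n$, and $\bG$ defines a
class $\kappa\in H^{2}(\Gad\rtimes\cA,\mu)$.

For $j=1,2$, the group $\lara{F}$ has cohomology in $\ZZ_{p}(j)$ only in
degree one, where it is the finite cyclic group
$\Theta_{j}=\ZZ_{p}(j)/((\eta q)^{j}-1)$. Therefore
\[ K=\mathrm{R}\Gamma(\lara{F},\mu)
=\big(\Theta_{1}\xrightarrow{\;n\;}\Theta_{1}\big), \]
a complex of $\cA/\lara{F}$-modules in degrees $0$ and $1$. We have
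$H^{\ast}(S^{+},\mu)=H^{\ast}(S,K)$, so $\kappa$ yields a class in
$H^{2}(\Aut(L),K)$. We denote it, and its pullbacks, by $\kappa$ too. On
$L$ it identifies $H_{2}(L,\ZZ_{p})$ with $H^{0}K=\mu^{F}$. The group
$D=H^{1}K$ is the $p$-part of the group of outer diagonal automorphisms,
and $D\rtimes\Phi_{p}$ is a Sylow $p$-subgroup of $\Out(L)$. The image $c$
of $\kappa$ in $H^{1}(\Aut(L),D)=H^{1}(\Out(L),D)$ is, up to sign, the
class of the projection onto $D$.

Let $\beta$ be the Bockstein map from $\mu\otimes\mu$ to $\ZZ_{p}(2)$. It
induces a pairing $K\otimes^{\mathrm{L}}K\to\Theta_{2}$, and hence a
symmetric product $y\cdot z=\beta(y\cup z)$ on $H^{2}(\Gamma,K)$, with
values in $H^{4}(\Gamma,\Theta_{2})=H^{5}(\Gamma^{+},\ZZ_{p}(2))$. For
$\mathrm{PU}(n)$, the topological computation behind the next result is
known from \cite{Wo:82,AW:14}.

\begin{proposition}\label{square}
We have $\kappa\cdot\kappa=0$. Suppose that $n_{p}\leq(q-\eta)_{p}$, and
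let $s\in H^{2}(X_{\omega},K)$. If $s\cdot\kappa$ is inflated from
$X_{\omega}$, then $s=0$.
\end{proposition}
\begin{proof}
By \cite[Theorem~1.4]{FM:84}, $\bG$ has the same $p$-adic cohomology as
the classifying space of the corresponding compact Lie group. So
$H^{j}(\bG,\ZZ_{p})=0$ for $j=1,2,3,5$, and $H^{4}(\bG,\ZZ_{p})\cong\ZZ_{p}$.
A generator restricts, on a maximal torus, to the invariant quadratic
form with value $1$ on the coroots. The Eilenberg--Mac~Lane space
$K(\mu,2)$ has $p$-adic cohomology $0$ in degree $4$ and $\ZZ/n_{p}$ in
degree $5$. The fibration of $B\Gad$ over it gives an exact sequence
\[ 0\to H^{4}(\Gad,\ZZ_{p})\to H^{4}(\bG,\ZZ_{p})\to\ZZ/n_{p}
\to H^{5}(\Gad,\ZZ_{p})\to 0. \]
A class from $\Gad$ gives a form which is $p$-integral on the coweights.
The generator takes the value $(n-1)/2n$ on a fundamental coweight in
type $A$, and the value $2/3$ in type $E_{6}$. So $H^{4}(\Gad,\ZZ_{p})$ has
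index $n_{p}$, and $H^{5}(\Gad,\ZZ_{p})=0$. Restriction to the torus also
shows that $\cA$ acts trivially on $H^{4}(\Gad,\ZZ_{p}(2))$. Hence these
classes extend to $\Gad\rtimes\cA$, and
$H^{5}(\Gad\rtimes\cA,\ZZ_{p}(2))\cong H^{1}(\cA,\ZZ_{p})$ is
torsion-free. Thus $\beta(\kappa\cup\kappa)=0$.

Now let $n_{p}\leq(q-\eta)_{p}$, so that $\mu\leq\bG^{F}$. After
$p$-completion, the homotopy fiber of $B\bG^{F}\to B\bG$ is the compact
Lie group \cite[Theorem~12.2]{Fr:82}. It has no cohomology in degrees
$1$, $2$ and $4$, so $H^{4}(\bG,\ZZ_{p})$ maps onto
$H^{4}(\bG^{F},\ZZ_{p})$. As above, $H^{4}(L,\ZZ_{p})$ is the kernel of the
map from the latter group to $\ZZ/n_{p}$. So it is the image of
$H^{4}(\Gad,\ZZ_{p})$, and every class in $H^{4}(L,\ZZ_{p}(2))$ extends to
$\Gamma^{+}$.

Consider the Lyndon--Hochschild--Serre spectral sequence for $L$ in
$\Gamma^{+}$, with coefficients $\ZZ_{p}(2)$. We have just seen that no
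nonzero differential arrives at
$E_{2}^{2,3}=H^{2}(X_{\omega}^{+},H^{3}(L,\ZZ_{p}(2)))$. The class
$\beta(s\cup\kappa)$ has filtration at least $2$. Its leading term is the
image of $s\in H^{2}(X_{\omega}^{+},\mu)$ under the coefficient map
\[ \mu\xrightarrow{\;\cup\,\kappa\;}H^{2}(L,\mu\otimes\mu)
\xrightarrow{\;\beta\;}H^{3}(L,\ZZ_{p}(2)). \]
Both arrows are isomorphisms, since $H_{2}(L,\ZZ_{p})=\mu$. An inflated
class has filtration $5$, so the second assertion follows.
\end{proof}

Let $\varepsilon$ be the character, with values in $\FF_{p}^{\times}$, by
which $X_{\omega}$ acts on $H_{2}(L,\ZZ_{p})/p$. The actions on $K$ and
$\Theta_{2}$ factor through $(\varepsilon,\varphi)$. The module
$H_{2}(L,\ZZ_{p})=\Tor_{2}^{\ZZ_{p}\Gamma}(\ZZ_{p}X_{\omega},\ZZ_{p})$ is
common. So $\varepsilon$ factors through $\tX_{\omega}$ if and only if
$\varepsilon'$ does, and then $\varepsilon=\varepsilon'$. This is the case
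if $Z_{\omega}\neq 1$, because $\varepsilon$ then factors through $X_{1}$.

\begin{proposition}\label{diag}
There is $u\in\ZZ_{p}^{\times}$ such that $c'=uc$ in the cohomology of
every $p$-subgroup of $\tX_{\omega}$. If $Z_{\omega}\neq 1$ and the
component is not exceptional, then moreover $\kappa'=u\kappa$ in
$\Ext^{2}_{\ZZ_{p}\Gamma}(\ZZ_{p},K)$.
\end{proposition}
\begin{proof}
If $\varepsilon$ does not factor through $\tX_{\omega}$, then a normal
$p'$-subgroup of $X_{\omega}$ acts on $D$ without nonzero fixed points. So
$c=0$, and likewise $c'=0$. We may therefore assume that
$\varepsilon=\varepsilon'$ on $\tX_{\omega}$. By Proposition~\ref{field},
$K$, $\Theta_{2}$ and the pairing are then common. In the exact sequence
\[ 0\to H^{2}(X_{\omega},K)\to H^{2}(\Gamma,K)
\to\Hom(H_{2}(L,\ZZ_{p}),H^{0}K) \]
the first map is common. Each of $\kappa$ and $\kappa'$ generates its
cokernel. So
\[ \kappa'=u\kappa+s\quad\text{with $u\in\ZZ_{p}^{\times}$ and
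$s\in H^{2}(X_{\omega},K)$.} \]
Since $\ZZ_{p}A$ is common, we can take $s$ to be inflated from $Y$. We
distinguish three cases, which together cover all possibilities.

\emph{When $Y\cap D=1$.}
A Sylow $p$-subgroup of $Y$ embeds in $\Phi_{p}$, so it acts faithfully
on the cyclic group $\Theta_{1}$. As $p$ is odd, $\Theta_{1}$ is
cohomologically trivial. Thus $H^{2}(Y,K)=0$ and $s=0$.

\emph{When $n_{p}>(q-\eta)_{p}$, or when $Z_{\omega}=1$ and
$\varepsilon\neq 1$.}
In view of the first case, only the assertion about $c$ is needed. Let
$Y_{1}$ be the quotient of $Y$ by the image of $N_{0}$. It is a common
quotient of $\tX_{\omega}$, from which $c$ and $c'$ are inflated. Let
$D_{1}$ be the Sylow $p$-subgroup of the kernel of $\varphi$ on $Y_{1}$.
It is normal, and $c$ and $c'$ restrict to embeddings of $D_{1}$ in the
cyclic group $D$. These differ by a unit. It remains to see that
$H^{1}(Y_{1}/D_{1},D)=0$. If $n_{p}>(q-\eta)_{p}$, then $D=\Theta_{1}$ is
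cohomologically trivial as before. If $\varepsilon\neq 1$, the normal
$p$-complement of $Y_{1}/D_{1}$ has no nonzero fixed points on $D$.

\emph{When $n_{p}\leq(q-\eta)_{p}$, and $Z_{\omega}\neq 1$ or
$\varepsilon=1$.}
We show that the products on $\Ext^{2}_{\ZZ_{p}\Gamma}(\ZZ_{p},K)$ formed
with $\Gamma$ and with $\Gamma'$ agree up to a unit of $\OO$. Then
$0=\kappa'\cdot\kappa'=2u\,s\cdot\kappa+s\cdot s$, and $s=0$ by
Proposition~\ref{square}.

Let $Q$ be the image of $(\varepsilon,\varphi)$, and let $B$ be the
principal block of $\OO\Gamma$. As $\kappa\neq 0$, the character
$\varepsilon$ belongs to $B$. So the block idempotent is supported on the
kernel of $\varepsilon$. By Proposition~\ref{desc}(iii), $B$ is induced
from the group of pairs in $\Gamma\times\Gamma'$ on which $\varepsilon$
agrees. By Proposition~\ref{pquot}, $\varphi$ agrees on the pairs in a
vertex of $B$. Green's theorem now gives a grading
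$B=\bigoplus_{q\in Q}B_{q}$ as a $\Gamma$-$\Gamma'$-bimodule.

Let $J$ be the image of $1$ under the map $B\to B\otimes\OO Q$ which sends
$y\in B_{q}$ to $y\otimes q$. With $\gamma$ and $\gamma'$ as in
Section~\ref{Sec:bases}, we have $\gamma(y)J=J\gamma'(y)$ for all $y$. The
$\OO Q$-linear extension of the map is bijective and equals right
multiplication by $J$, so $J$ is a unit. Hence, for a $B$-module $V$ and
an $\OO Q$-module $V_{1}$, it gives a natural isomorphism between the two
module structures on $V\otimes V_{1}$. The grading of $B$ passes to its
quotient $\OO Q$, where the part of degree $1$ is spanned by a unit $m$.
So the image of $J$ in $\OO Q\otimes\OO Q$ is
$\mathrm{d}(m)^{-1}(m\otimes 1)$, where $\mathrm{d}$ is the diagonal map.

The product $y\cdot z$ is the composite of $z$, of
$y\otimes 1\colon\ZZ_{p}\otimes K\to K\otimes^{\mathrm{L}}K[2]$, and of the
pairing. Its two versions therefore differ only by the action of $J$ on
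$\OO\otimes K$ and on $\OO\otimes K\otimes^{\mathrm{L}}K$. The unit $m$
acts as a scalar on each of $\OO$, $\OO\otimes K$ and
$\OO\otimes\Theta_{2}$, and the pairing is equivariant for the diagonal
action. So the two products differ by a scalar unit.
\end{proof}

\section{The Sylow subgroups}\label{Sec:sylow}

We first put the local results into a uniform shape. Let $U$ be a Sylow
$p$-subgroup of $\Aut(L)$.

For the groups of Section~\ref{Sec:diag}, every $u\in\ZZ_{p}^{\times}$ is
realized on $U$. By this we mean that $U$ has an automorphism $\psi$ which
normalizes $U\cap L$, acts on $D\rtimes\Phi_{p}$ as $(u^{-1},1)$, and
satisfies $\psi^{\ast}\kappa=u^{-1}\kappa$. In type $E_{6}$ only
$u=\pm 1$ matters, and we conjugate by a suitable element of $\sigma L$.
In type $A$, let $\mathbf{T}_{p}$ be the group of diagonal matrices of
$p$-power order in $\bG$. Let $P_{0}$ be a Sylow $p$-subgroup of the group
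of permutation matrices. We can take
$U=(\mathbf{T}_{p}/\mu)^{F}\rtimes(P_{0}\times\Phi_{p})$. Then $\psi$ is
induced by the automorphism of $\mathbf{T}_{p}\rtimes(P_{0}\times\cA)$
which raises $\mathbf{T}_{p}$ to the power $u^{-1}$ and fixes the
complement.

Suppose that $Z_{\omega}\neq 1$ and that $L$ is neither one of these
groups nor $\PSU(4,3)$. Then $p=3$, and $L$ is one of $A_{6}$, $A_{7}$,
$G_{2}(3)$, $\Omega_{7}(3)$, $M_{22}$, $J_{3}$, $\mathit{McL}$,
$\mathit{Suz}$, $\mathit{O'N}$, $\mathit{Fi}_{22}$ and
$\mathit{Fi}_{24}'$. In each case $K=H_{2}(L,\ZZ_{3})$ has order $3$, and
$\Out(L)$ is a $2$-group which acts nontrivially on $K$. We regard $K$ as
a complex in degree $0$, and set $D=0$. As in Section~\ref{Sec:diag}, $K$
is a common $\tX_{\omega}$-module. The universal class of $L$ extends
uniquely to $\kappa\in H^{2}(\Aut(L),K)$. It generates $H^{2}(A,K)$, so
$\kappa'=u\kappa$ with $u=\pm 1$, by Proposition~\ref{chars}. Again $u$ is
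realized on $U$, by an automorphism of $L$.

\begin{proof}[Proof of Theorem~\ref{MT}]
We may assume that $H$ is a group basis of $\ZZ G$ and that
$\mathrm{O}_{p'}(G)=1$, and we normalize $H$ as in Theorem~\ref{rigid}.
Choose Sylow $p$-subgroups $P$ of $\bar{G}$ and $P'$ of $\bar{H}$ with the
same image $\tP$ in $\tX$. The kernel of $P\to\tP$ is $P\cap\bar{N}$. We
apply Sections~\ref{Sec:desc}--\ref{Sec:diag} to one point in each
$\Omega_{i}$, and transport the results to the other points by
conjugation.

Let $\nu$ run through representatives of the $\tP$-orbits on $\Omega$,
and let $U_{\nu}$ be the group $U$ for $L_{\nu}$. Changing the
identifications of the simple factors, we can assume that the stabilizers
$P_{\nu}$ and $P_{\nu}'$ act through $U_{\nu}$. This gives homomorphisms
\[ a_{\nu},a_{\nu}'\colon\tP_{\nu}\to U_{\nu}/(U_{\nu}\cap L_{\nu}). \]
By Propositions~\ref{field}, \ref{graph} and \ref{diag} we can further
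assume that $a_{\nu}=\psi_{\nu}a_{\nu}'$. Here $\psi_{\nu}$ realizes the
unit $u$ if one has been defined, and is the identity otherwise. Where
$\kappa$ has been defined, only inner-diagonal changes of the
identifications are needed, and these do not affect $\kappa$.

Form the fiber product, over $\tP$, of the wreath products
$U_{\nu}\wr\tP$ taken along the orbits. The usual embedding identifies $P$
with the full preimage of the copy of $\tP$ which the $a_{\nu}$ define
modulo the groups $U_{\nu}\cap L_{\nu}$. The same holds for $P'$. So the
$\psi_{\nu}$ induce an isomorphism $\alpha\colon P'\to P$ over $\tP$. This
proves (ii).

Now suppose that there is no exceptional component. Let
$\xi\in\Ext^{2}_{\Lambda}(\ZZ_{p},Z)$ be the common extension class. We
have to modify $\alpha$ so that $\alpha^{\ast}(\xi|_{P})=\xi|_{P'}$. Let
$\bK$ be the direct sum of the complexes $\Ind_{\tX_{\omega}}^{\tX}K$ over
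the orbits with $Z_{\omega}\neq 1$. Let
$\bk\in\Ext^{2}_{\Lambda}(\ZZ_{p},\bK)$ be the sum of the images of the
classes $\kappa$. Under Shapiro's lemma, the components of $\bk|_{P}$ are
the classes $\kappa|_{P_{\nu}}$. By Proposition~\ref{desc}(ii), those of
$\bk|_{P'}$ are the classes $u^{-1}\kappa'|_{P_{\nu}'}$. The choice of the
$\psi_{\nu}$ gives
\begin{equation}\label{kappa}
\alpha^{\ast}(\bk|_{P})=\bk|_{P'}.
\end{equation}

The restriction of $\xi$ to $\bar{N}$ is given by an $\tX$-homomorphism
$\iota\colon H^{0}\bK\to Z$. Let $\bK_{Z}$ be the pushout of $\bK$ along
$\iota$. It is a complex in degrees $0$ and $1$, with $H^{0}\bK_{Z}=Z$ and
$H^{1}\bK_{Z}=\bD$, the direct sum of the modules $\Ind D$. Write $j$ for
the inclusion $Z\to\bK_{Z}$. The classes $j\xi$ and $\iota\bk$ agree on
the perfect group $\bar{N}$, and $N_{0}/N$ is a $p'$-group. Therefore
\[ j\xi=\iota\bk+\zeta\quad\text{in }\Ext^{2}_{\Lambda}(\ZZ_{p},\bK_{Z}),
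\quad\text{with $\zeta$ inflated from $\tX$.} \]
Since $\alpha$ lies over $\tP$, it follows from \eqref{kappa} that $j$
annihilates $\alpha^{\ast}(\xi|_{P})-\xi|_{P'}$. So this difference is
$\partial d$ for some $d\in\bD^{\tP}$, where $\partial$ is the connecting
map from $H^{0}(-,\bD)$ to $H^{2}(-,Z)$.

We remove it with a diagonal automorphism. Let $G_{0}=\bar{N}P$. As
above, $G_{0}$ is the full preimage of a copy of $\tP$ in the fiber
product of the groups $\Aut(L_{\nu})\wr\tP$. Since $d$ centralizes this
copy, a lift $\tau$ of $d$ normalizes $G_{0}$. Let
$G_{1}=G_{0}\rtimes\ZZ$, with the generator acting as $\tau$. The classes
$\kappa$ are defined on the whole automorphism groups, so
$y=\iota\bk+\zeta$ extends from $G_{0}$ to $G_{1}$. Its image in
$H^{1}(G_{1},\bD)$ vanishes on $G_{0}$ and has the value $\pm d$ on the
generator.

The cohomology of $G_{1}$ is computed by the mapping cone of
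$\tau^{\ast}-1$ on the cochains of $G_{0}$. So $y$ is represented by a
pair $(y_{0},y_{1})$, where the coboundary of $y_{1}$ is
$(\tau^{\ast}-1)y_{0}$. We can take $y_{0}$ to be a cocycle for $\xi$ with
values in $Z$. Then $y_{1}$ is a cocycle modulo $Z$, and it represents
$\pm d$ in $H^{1}(G_{0},\bK_{Z}/Z)=\bD^{\tP}$. Hence
$\tau^{\ast}\xi-\xi=\pm\partial d$ on $G_{0}$. By Sylow's theorem we can
multiply $\tau$ by an element of $\bar{N}$ so that it normalizes $P$.
Composing $\alpha$ with $\tau$ or $\tau^{-1}$, we obtain an isomorphism
$P'\to P$ over $\tP$ which matches the two extension classes. It lifts to
an isomorphism between the preimages of $P'$ in $H$ and of $P$ in $G$.
These are Sylow $p$-subgroups, and (i) is proved.
\end{proof}

\begin{remark}
The exceptions come from the method, and we know of no counterexample. In
case (E2) the second assertion of Proposition~\ref{square} is not
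available, so the scalars by which the identification acts on the
multiplier and on the diagonal automorphisms are not tied together. In
case (E1) the $3$-part of the multiplier is elementary abelian of order
$9$, and $\Out(L)$ induces only $8$ of its $48$ automorphisms.
\end{remark}

\end{document}
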